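\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\one}{\mathbf{1}}

\title{Nonparametric regression using deep ReLU networks\\ trained to zero training error}
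\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider nonparametric regression in fixed dimension and a fully connected ReLU network of polynomial width with the standard random initialization. The network is trained by stochastic gradient descent, without penalty or early stopping, until it interpolates the noisy data. It has been conjectured that such an estimator cannot be consistent. It is shown that the answer is decided by the depth $L$. For a design of intrinsic dimension $m>1$, the estimator is consistent if and only if $n^{1/m}\ll L\ll n$. For $m>2$ and H\"older smoothness $\beta<(m-1)/2$, the worst-case risk in this range has the exact order $(L/n)^{2\beta/(m-1)}+(n/L^m)^{1/(m-1)}$. A suitable depth therefore gives the minimax rate $n^{-2\beta/(2\beta+m)}$ without logarithmic factors. For designs spread over a sphere, the minimax rate is attained up to $\beta=m-1$ and not beyond. The results rest on a description, sharp in $L$, of the norm that training implicitly minimizes.
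\end{abstract}

\section{Introduction}

We are given $n$ independent and identically distributed pairs $(\bX_i,Y_i)$ satisfying
\begin{align}
Y_i=f_0(\bX_i)+\eps_i,\qquad i=1,\ldots,n. \label{eq.mod}
\end{align}
The errors are standard normal and independent of the covariates, whose dimension is fixed. The goal is to estimate $f_0$. This article studies the plainest form of deep learning: take a fully connected ReLU network, initialize it at random in the usual way, and run stochastic gradient descent (SGD) until the training error is zero.

Schmidt-Hieber \cite{SH} proved that least squares estimators over sparse deep ReLU networks are nearly minimax in this model. The discussants \cite{GMMM,Shamir} objected that practical networks are dense and overparametrized, and that their complexity is controlled by the training algorithm. In the rejoinder \cite[Section 1]{SHR}, it is conjectured that this implicit regularization is too weak to make an overfitted network consistent under additive noise, and the conjecture is explicitly extended to deep networks. The supporting argument is that SGD converges to a spline interpolant, which follows the noise.

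Later work supports this view. Interpolation with the tangent kernel of a ReLU network of any fixed depth is inconsistent in fixed dimension \cite{Haas}. The consistent gradient-trained interpolating networks that we know of in this setting use a specially designed activation function \cite{Haas,RBU} or initialization \cite{Park}. Large depth has not looked promising either, since for ReLU the infinite depth limit predicts a constant away from the data \cite{Huang,RBU,Xiao}.

We show that there is a wide range of depths between these two failures in which the conjecture is false. If the covariates have intrinsic dimension $m>1$, then the interpolating network with $L$ hidden layers is consistent if and only if
\[
n^{1/m}\ll L\ll n .
\]
Inside this range the depth acts as a smoothing parameter. For $m>2$ and a range of H\"older smoothness indices $\beta$, we determine the order of the worst-case risk for every $L$. The choice $L\asymp n^{(2\beta+1)/(2\beta+m)}$ gives the minimax rate $n^{-2\beta/(2\beta+m)}$. The bounds concern the actual output of SGD applied to all parameters of a finite network. No sparsity is imposed and no optimization error is left unspecified.

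It remains true that SGD finds a kind of spline. On the $d$-dimensional sphere, the spline minimizes a norm equivalent to a combination of two Sobolev norms, of orders $(d-1)/2$ and $(d+1)/2$, whose squares have the weights $L$ and $1/L$. For fixed depth the higher order dominates. For growing depth, the noise can be absorbed by spikes of width $1/L$, and the lower order term smooths what is left.

The scope of the results is as follows. The width is a large power of $nL$, and training stays close to the initialization. The estimator is then nearly affine in the responses. It adapts to low-dimensional structure of the design, but we do not claim the rates of \cite{SH} under a composition assumption on $f_0$. Designs of dimension $m\leq1$ and narrow networks are not treated.

Section \ref{sec.def} defines the estimator and Section \ref{sec.main} contains the main results. Examples are given in Section \ref{sec.ex} and lower bounds in Section \ref{sec.lb}. Related work is summarized in Section \ref{sec.lit}. The statistical proofs are in Section \ref{sec.proofs}, and the training dynamics are analyzed in the appendix.

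{\it Notation:} We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The norm and inner product of $L^2(P)$ are $\|\cdot\|_P$ and $\langle\cdot,\cdot\rangle_P$. The subscript $2$ refers to the uniform probability measure on the unit sphere $\Sd\subset\R^{d+1}$. The relations $\lesssim$ and $\asymp$ hold up to constants that may depend on the dimension, the design and the function class, but never on the sample size, the depth or the width. The minimum of $a$ and $b$ is $a\wedge b$.

\section{Mathematical definition of the trained network}
\label{sec.def}

{\bf Design and function classes:} The inputs are normalized, so that the law $P$ of $\bX_i$ lives on $\Sd$, with $d\geq2$. Covariates in $[0,1]^d$ are a special case, see Section \ref{sec.ex}. We assume that $P$ is {\it $m$-regular} for some real $m>1$. This means that for a constant $C_P$,
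\begin{align}
C_P^{-1}r^m\leq P\{\by:|\by-\bx|\leq r\}\leq C_Pr^m\qquad\text{for all }\bx\in\supp P,\ 0<r\leq1. \label{eq.reg}
\end{align}
We call $P$ a {\it full design} if it has a density on $\Sd$ that is bounded away from zero and infinity. In that case $m=d$.

The regression function is measurable and bounded by a constant $F$. The class $\mC^\beta(K)$ consists of the restrictions to $\Sd$ of functions on $\R^{d+1}$ with $\beta$-H\"older norm at most $K$. For integer $\beta$, the derivatives of order $\beta-1$ are required to be Lipschitz.

{\bf Network and initialization:} Let $\sigma(x)=\max(x,0)$ act componentwise and put $\sigma_{\bv}(\by)=\sigma(\by-\bv)$. As in \cite{SH}, a network with $L\geq2$ hidden layers is a function
\[
f_\vartheta(\bx)=W_L\sigma_{\bv_L}W_{L-1}\cdots W_1\sigma_{\bv_1}W_0\bx,\qquad \vartheta=(W_0,\ldots,W_L,\bv_1,\ldots,\bv_L).
\]
The width vector is $(p_0,\ldots,p_{L+1})=(d+1,p,\ldots,p,1)$. We use the initialization of He et al.\ \cite{He}: the shift vectors are zero, and the entries of $W_l$ are $\mathcal N(0,2/p_l)$, independently of each other and of the data. The initial parameter and network are denoted by $\vartheta_{\rm in}$ and $\fin$.

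{\bf Training:} In each epoch, $\{1,\ldots,n\}$ is partitioned into batches in an arbitrary, possibly random, way. For each batch $I$ in turn, all parameters are updated by
\[
\vartheta\ \leftarrow\ \vartheta-\eta\sum_{i\in I}\big(f_\vartheta(\bX_i)-Y_i\big)\nabla_\vartheta f_\vartheta(\bX_i).
\]
Gradients are computed by backpropagation with $\sigma'(0)=0$. This covers full gradient descent and SGD with reshuffling. The width and the learning rate satisfy
\begin{align}
p\geq(nL)^{C_0},\qquad 0<\eta\leq (pLn^8)^{-1}, \label{eq.width}
\end{align}
where $C_0$ is an absolute constant. The proof works with $C_0=1000$, and we have not tried to reduce the exponents. The estimator $\widehat f_n$ is the network at the limit of the parameter sequence. If there is no limit, we set $\widehat f_n=0$. The risk is
\[
R(\widehat f_n,f_0):=E\big[1\wedge\|\widehat f_n-f_0\|_P^2\big],
\]
where the expectation includes the randomness of the algorithm. Truncating the loss limits the effect of the rare event that training fails. The risk tends to zero exactly when $\|\widehat f_n-f_0\|_P\to0$ in probability.

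The assumptions of this section are in force throughout. All statements are for $n\geq n_0$, where $n_0$ does not depend on $L$, $p$ or $\eta$.

\section{Main results}
\label{sec.main}

The first result identifies the depths for which overfitting is compatible with consistency.

\begin{thm}
\label{thm.cons}
With probability $1-O(n^{-2})$, SGD converges and $\widehat f_n(\bX_i)=Y_i$ for all $i$. For a sequence of depths $L=L_n$, we have $R(\widehat f_n,f_0)\to0$ for every bounded measurable $f_0$ if and only if
\[
L_n/n^{1/m}\to\infty\qquad\text{and}\qquad L_n/n\to0 .
\]
If one of the two conditions fails, then $\widehat f_n$ is inconsistent for some infinitely differentiable $f_0$.
\end{thm}

For the networks considered here, the conjecture of \cite{SHR} is thus correct as long as $L\lesssim n^{1/m}$. This includes logarithmic depth. It fails as soon as the depth is of larger order but still $o(n)$. The second result gives the order of the risk in the intermediate range.

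\begin{thm}
\label{thm.rate}
Let $m>2$ and $\beta,K>0$. Suppose that
\begin{itemize}
\item[(i)] $\beta<(m-1)/2$, or
\item[(ii)] $P$ is a full design.
\end{itemize}
Put $\beta^*=\beta\wedge(m-1)$. Then, uniformly over $n^{1/m}\leq L\leq n$,
\[
\sup_{f_0\in\mC^\beta(K)}R(\widehat f_n,f_0)\ \asymp\ \Big(\frac Ln\Big)^{\frac{2\beta^*}{m-1}}+\Big(\frac n{L^m}\Big)^{\frac1{m-1}} .
\]
\end{thm}

The first term is a squared bias and the second is a variance. Adding layers adds parameters and yet reduces the variance. Balancing the two terms gives the following.

\begin{cor}
\label{cor.minimax}
Under the conditions of Theorem \ref{thm.rate}, let $\beta\leq m-1$ and $L\asymp n^{(2\beta+1)/(2\beta+m)}$. Then
\[
\sup_{f_0\in\mC^\beta(K)}R(\widehat f_n,f_0)\asymp n^{-\frac{2\beta}{2\beta+m}} .
\]
\end{cor}

This is the minimax rate \cite{Stone}. The usual lower bound argument with disjoint bumps \cite[Chapter 2]{Tsy} uses no property of the design other than \eqref{eq.reg}.

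We now describe the three results behind these theorems. Define
\[
\varphi(u)=\frac{\sqrt{1-u^2}+(\pi-\arccos u)u}{\pi},\qquad \rho_0(u)=u,\qquad \rho_{l+1}=\varphi\circ\rho_l,
\]
and
\begin{align}
\kappa(u)=\frac1L\sum_{l=1}^L\rho_l(u)\prod_{j=l}^{L-1}\varphi'\big(\rho_j(u)\big),\qquad -1\leq u\leq1. \label{eq.kappa}
\end{align}
Then $\kappa(\bx\cdot\by)$ is the neural tangent kernel \cite{Jacot} of our parametrization, normalized so that $\kappa(1)=1$. Let $\mH$ be its reproducing kernel Hilbert space on $\Sd$. For $\by\in\R^n$, let $I_n\by$ be the function of smallest $\mH$-norm that takes the value $y_i$ at $\bX_i$ for each $i$. For a function $f$, we write $I_nf$ for the interpolant of $(f(\bX_i))_i$. Set
\[
\widetilde f_n:=I_n(Y_1,\ldots,Y_n)+\fin-I_n\fin .
\]

\begin{thm}
\label{thm.lin}
With probability $1-O(n^{-2})$, SGD converges, $\widehat f_n$ interpolates the data, and $\|\widehat f_n-\widetilde f_n\|_P\leq1/n$. Moreover, for all $\bx,\bx'\in\Sd$,
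\begin{align}
E\big[\fin(\bx)^2\big]\lesssim1,\qquad E\big[(\fin(\bx)-\fin(\bx'))^2\big]\lesssim L^{-2}. \label{eq.init}
\end{align}
\end{thm}

Linearization results of this type are known \cite{ALS,Arora}. We prove the version that we need in the appendix. By \eqref{eq.init}, a deep network is almost constant at initialization. For this reason we do not have to symmetrize it or scale down its output.

For a function $g$ on $\Sd$, let $g^{(\ell)}$ be its projection onto the spherical harmonics of degree $\ell$. Write $\overline g=g^{(0)}$ for its mean and $[g]_s^2=\sum_{\ell\geq1}\ell^{2s}\|g^{(\ell)}\|_2^2$ for the squared Sobolev seminorm of order $s$.

\begin{thm}
\label{thm.norm}
With constants depending only on $d$, we have for all $L\geq2$,
\[
\|g\|_{\mH}^2\ \asymp\ \overline g^{\,2}+L\,[g]_{(d-1)/2}^2+\frac1L\,[g]_{(d+1)/2}^2 .
\]
\end{thm}

The two orders lie on opposite sides of the critical order $d/2$. This suggests the following picture. A bump of height one and width $r$ has squared norm of order $Lr+1/(Lr)$. The cheapest width is $1/L$, and at this width a spike costs about its squared height. If an interpolant is split into a smooth part $g$ and spikes at the design points, its cost is about
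\[
\sum_{i=1}^n\big(Y_i-g(\bX_i)\big)^2+L\,[g]_{(d-1)/2}^2 .
\]
This is a penalized least squares criterion, with the depth as the penalty level. The spikes cover a set of $P$-measure about $n/L^m$, and the penalty is negligible for fixed smooth $g$ if $L\ll n$. The following oracle inequality makes the picture rigorous.

\begin{thm}
\label{thm.oracle}
Let $n^{1/m}\leq L\leq n$ and $\nu=(L^m/n)^{1/(m-1)}$. Then
\[
R(\widehat f_n,f_0)\lesssim\inf_{g\in\mH}\Big(\|g-f_0\|_P^2+\frac{\|g\|_{\mH}^2}n\Big)+v_n,\qquad
v_n:=\begin{cases}\nu^{-1},&m>2,\\ \nu^{-1}\log(e\nu),&m=2,\\ \nu^{1-m},&1<m<2.\end{cases}
\]
\end{thm}

Near the threshold $L=n^{1/m}$, many spikes overlap and the kernel matrix has small eigenvalues. We handle this with a leave-one-out inequality that weights each observation by the distance to its nearest neighbor (Lemma \ref{lem.loo}). The argument needs no concentration of the kernel matrix. This is why the thresholds and the rates in Theorems \ref{thm.cons} and \ref{thm.rate} carry no logarithmic factors.

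\section{Examples of specific designs and responses}
\label{sec.ex}

{\it The unit hypercube:} Suppose, as in \cite{SH}, that the covariates lie in $[0,1]^d$. Assume that $d\geq2$ and that their density is bounded away from zero and infinity. Give the network the input $(\bx,1)/|(\bx,1)|$. This map is a diffeomorphism from $\R^d$ onto an open hemisphere, so the new design is $d$-regular. A H\"older ball on the cube is mapped into some $\mC^\beta(K)$, by Whitney extension and multiplication with a smooth cutoff.

The interpolating network is therefore consistent exactly when $n^{1/d}\ll L\ll n$. For instance, $L=\lceil n^{2/3}\rceil$ contradicts the conjecture of \cite{SHR} in every dimension $d\geq2$. For $d\geq3$ and $\beta<(d-1)/2$, Corollary \ref{cor.minimax} gives the rate $n^{-2\beta/(2\beta+d)}$. The required depth grows slowly in high dimension. For Lipschitz functions and $d\geq4$ it is $L\asymp n^{3/(2+d)}$.

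{\it Low-dimensional designs:} Condition \eqref{eq.reg} holds if $P$ has a density, bounded away from zero and infinity, on a compact smooth $m$-dimensional submanifold. It also holds for the natural measure on many fractal sets. All exponents above then depend on $m$ and not on $d$, although the algorithm does not know the support. The single choice $L=\lceil n/\log n\rceil$ is consistent for all regular designs of dimension larger than one.

{\it Classification with label noise:} The proofs of the upper bounds only use that, given the design, the errors are independent and centered with variance at most one. They therefore apply to labels $Y_i\in\{0,1\}$, with $f_0$ the conditional class probability. Under the conditions of Corollary \ref{cor.minimax}, the classifier $\one(\widehat f_n>1/2)$ reproduces every training label with high probability. Its excess misclassification risk is at most $1\wedge2\|\widehat f_n-f_0\|_P$, and this has expectation $O(n^{-\beta/(2\beta+m)})$.

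\section{Suboptimality of networks that are too shallow or too deep}
\label{sec.lb}

The next theorem provides the lower bounds in Theorems \ref{thm.cons} and \ref{thm.rate}. Its first part holds for each individual regression function.

\begin{thm}
\label{thm.lb}
Let $\beta,K>0$. There is a constant $c_0>0$ such that the following holds.
\begin{itemize}
\item[(i)] If $L\leq c_0n$, then $R(\widehat f_n,f_0)\gtrsim1\wedge(n/L^m)^{1/(m-1)}$ for every $f_0$ bounded by $F$.
\item[(ii)] If $L\geq n^{1/m}$, then $\sup_{f_0\in\mC^\beta(K)}R(\widehat f_n,f_0)\gtrsim(1\wedge L/n)^{2\beta/(m-1)}$.
\item[(iii)] If $P$ is a full design and $n^{1/d}\leq L\leq n$, then $\sup_{f_0\in\mC^\beta(K)}R(\widehat f_n,f_0)\gtrsim(L/n)^2$.
\end{itemize}
\end{thm}

Consequently, for a full design no choice of depth gives a worst-case rate faster than $n^{-2(d-1)/(3d-2)}$, however smooth the functions are. The restriction $\beta\leq m-1$ in Corollary \ref{cor.minimax} is thus a property of the estimator.

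\section{A brief summary of related theory for overparametrized networks}
\label{sec.lit}

{\bf Interpolating estimators:} Singular kernel smoothers can interpolate and be minimax optimal \cite{BRT}. In high dimension, minimum norm interpolation can mimic ridge regression \cite{BLLT,LR}. In fixed dimension, interpolation with the Laplace kernel is inconsistent for every bandwidth \cite{RZ}; see also \cite{Buch,Mall}. The use of disjoint bumps with nearest neighbor radii in Lemma \ref{lem.gram} comes from \cite{RZ,Buch}. Bounds on the smallest eigenvalue of tangent kernel matrices in terms of the minimal separation are given in \cite{KMM}. Exchangeability arguments for ridge regression can be found in \cite{MR}.

The closest work is that of Haas, Holzm\"uller, von Luxburg and Steinwart \cite{Haas}. They prove inconsistency for ReLU tangent kernels of fixed depth. They also show that adding a narrow spike to a kernel imitates a ridge penalty and gives optimal rates up to logarithmic factors. They realize such kernels in infinitely wide networks by adding fast oscillations to the activation function. The principle that a spike acts as a ridge is taken from there. We show that depth produces the spike in an unmodified ReLU network. The remaining part of the kernel then behaves like the unbounded kernel $|\bx-\by|^{-1}$, so their analysis does not apply.

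Benign overfitting of two-layer ReLU networks with a localized initialization is studied in \cite{Park}. In \cite{RBU}, infinitely wide and infinitely deep classifiers are shown to be consistent for activation functions tailored to the dimension, whereas ReLU leads to the majority vote.

{\bf Tangent kernels of deep networks:} The function $\varphi$ is due to \cite{CS}. For fixed depth, the Hilbert space of the ReLU tangent kernel is the Sobolev space of order $(d+1)/2$, whatever the depth is \cite{BB,CX}. Theorem \ref{thm.norm} refines this by finding the dependence of the norm on $L$. The decay of angles with depth and the degeneration of the kernel on a fixed data set are analyzed in \cite{HDR,Huang,Xiao,TG}. The angle recursion in Lemma \ref{lem.kernel} is known from these articles, and \cite{TG} observes that the kernel is close to an affine function of an inverse distance. We need bounds that are uniform over all distances, including those below $1/L$.

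{\bf Rates for gradient descent:} Optimal or nearly optimal rates for networks trained by gradient descent are obtained in \cite{Hu,KKM,Zhou}, among others. These results rely on a penalty or a prescribed number of steps, and they do not concern the interpolating limit. Convergence of the training error for deep ReLU networks of polynomial width was proved in \cite{ALS}. The perturbation argument in our appendix follows the method of that article.

\section{Proofs}
\label{sec.proofs}

Theorem \ref{thm.lin} is proved in the appendix, using only Lemmas \ref{lem.kernel} and \ref{lem.gram} from this section. It implies
\begin{align}
\tfrac12R(\widetilde f_n,f_0)-O(n^{-2})\leq R(\widehat f_n,f_0)\leq2R(\widetilde f_n,f_0)+O(n^{-2}), \label{eq.transfer}
\end{align}
so that we can work with $\widetilde f_n$.

\subsection{Properties of the kernel and proof of Theorem \ref{thm.norm}}

We have $\varphi(0)=1/\pi$ and $\varphi'(u)=1/2+\arcsin(u)/\pi$. Hence $\varphi$ and $\varphi'$ are power series with non-negative coefficients that sum to one. The same is then true for
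\[
\kappa(u)=\sum_{k\geq0}a_ku^k .
\]

\begin{lem}
\label{lem.kernel}
Uniformly over $L\geq2$ and $0<\theta\leq\pi/2$,
\[
\kappa'(\cos\theta)\asymp\frac{L}{\theta(1+L\theta)^2}.
\]
Moreover, $a_0\gtrsim1$, and $1-\rho_L\lesssim L^{-2}$ on $[-1,1]$.
\end{lem}

\begin{proof}
Define $\theta_+\in(0,\theta)$ by $\cos\theta_+=\varphi(\cos\theta)=\cos\theta+(\sin\theta-\theta\cos\theta)/\pi$. Taylor expansion gives $\theta_+=\theta-\theta^2/(3\pi)+O(\theta^3)$. Also $\varphi'(\cos\theta)=1-\theta/\pi$. Using continuity away from zero, we obtain uniformly on $(0,\pi/2]$,
\[
1/\theta_+-1/\theta\asymp1,\qquad \log\varphi'(\cos\theta)=3\log(\theta_+/\theta)+O(\theta^2).
\]
Put $t=1/\theta$ and $\theta_l=\arccos\rho_l(\cos\theta)$. The first relation gives $\theta_l\asymp1/(l+t)$, so that $\sum_l\theta_l^2\lesssim1$. The second relation then gives
\[
\Pi_{l,k}:=\prod_{j=l}^{k-1}\varphi'(\cos\theta_j)\asymp\Big(\frac{l+t}{k+t}\Big)^3,\qquad0\leq l\leq k .
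\]
At the point $\cos\theta$ we have $\rho_j'=\Pi_{0,j}$ and $\varphi''(\rho_j)=1/(\pi\sin\theta_j)\asymp j+t$. Furthermore, $\varphi'(\rho_j)\in[1/2,1]$, and $\rho_l\in[1/\pi,1]$ for $l\geq1$. Differentiation of \eqref{eq.kappa} yields
\begin{align*}
\kappa'&=\Pi_{0,L}+\frac1L\sum_{1\leq l\leq j<L}\rho_l\Pi_{l,L}\frac{\varphi''(\rho_j)}{\varphi'(\rho_j)}\Pi_{0,j}
\asymp\frac{t^3}{(L+t)^3}\Big(1+\frac1L\sum_{1\leq l\leq j<L}\frac{(l+t)^3}{(j+t)^2}\Big).
\end{align*}
Each term of the last sum is at most $L+t$. The terms with $l\geq L/2$ are of this order, and their number is of order $L^2$. Hence $\kappa'\asymp Lt^3/(L+t)^2$, which is the first claim.

For $\theta=\pi/2$ we get $a_0\asymp L^{-1}\sum_l\Pi_{l,L}\asymp1$. Finally, $\rho_1\geq0$ and $\varphi$ is increasing, so $\rho_L\geq\rho_{L-1}(0)=1-O(L^{-2})$.
\end{proof}

Let $\delta(\bx,\by)=|\bx-\by|\wedge|\bx+\by|$. Integrating the bound of Lemma \ref{lem.kernel} gives $\kappa(\cos\theta)-a_0\lesssim1/(1+L\theta)$ and $1-\kappa(\cos\theta)\lesssim L\theta$ for $\theta\leq\pi/2$. Since $|\kappa(u)-a_0|\leq\kappa(|u|)-a_0$, it follows that for all $\bx,\by\in\Sd$,
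\begin{align}
1-\kappa(\bx\cdot\by)\lesssim L|\bx-\by|,\qquad |\kappa(\bx\cdot\by)-a_0|\lesssim\frac1{1+L\delta(\bx,\by)} . \label{eq.point}
\end{align}

The next lemma converts Lemma \ref{lem.kernel} into bounds on the coefficients. It uses the standard Tauberian argument for dominated variation, see \cite[Section 2.10]{BGT}.

\begin{lem}
\label{lem.coef}
Let $\psi(T)=L\sqrt T/(L^2+T)$. There is an absolute constant $C_1$ such that for all $T\geq1$ and $\iota\in\{0,1\}$,
\[
\sum_{T\leq k\leq2T}a_k\ \lesssim\ \psi(T)\ \lesssim\sum_{T\leq k\leq C_1T,\ k\equiv\iota\bmod2}a_k .
\]
\end{lem}

\begin{proof}
Put $\Psi(T)=T\psi(T)$. Then $b^{1/2}\leq\Psi(bT)/\Psi(T)\leq b^{3/2}$ for $b\geq1$. Lemma \ref{lem.kernel} states that $\kappa'(1-1/T)\asymp\Psi(T)$. The first inequality follows from $\sum_{k\leq2T}ka_k\lesssim\kappa'(1-1/(2T))$.

By \eqref{eq.kappa}, $\kappa$ is a power series in $\varphi(u)$ with non-negative coefficients. Therefore $\kappa'=\varphi'Q$, where $Q(u)=\sum_kq_ku^k$ and $q_k\geq0$. Since $\varphi'\asymp1$ on $[0,1]$, we have $Q(1-1/T)\asymp\Psi(T)$, and as before $\sum_{k\leq T}q_k\lesssim\Psi(T)$.

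Now evaluate $Q$ at $1-1/(bT)$, where its value is of order $\Psi(bT)$. The terms with $k<T$ contribute $O(b^{-1/2}\Psi(bT))$. The terms with $k>b^2T$ contribute at most a constant times
\[
\Psi(bT)\sum_{j\geq0}(b2^{j})^{3/2}e^{-b2^j}.
\]
For a sufficiently large absolute constant $b$, we conclude that $\sum_{T\leq k\leq b^2T}q_k\gtrsim\Psi(T)$. Finally, $\kappa'=\varphi'Q$ gives $ka_k\geq q_{k-1}/2+q_{k-2}/\pi$. When $k$ runs through one parity class, every coefficient in the last sum appears on the right-hand side. This proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.norm}]
The integral operator with kernel $(\bx\cdot\by)^k$ acts on harmonics of degree $\ell$ as multiplication by
\[
\lambda_{k,\ell}=\frac{\Gamma(\frac{d+1}2)\,k!}{2^k\,(\frac{k-\ell}2)!\,\Gamma(\frac{k+\ell+d+1}2)}\qquad\text{if }k-\ell\in\{0,2,4,\ldots\},
\]
and by $\lambda_{k,\ell}=0$ otherwise. This is a standard consequence of the Funk--Hecke and Rodrigues formulas, see \cite{AM}. By Mercer's theorem,
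\[
\|g\|_{\mH}^2=\sum_{\ell\geq0}\mu_\ell^{-1}\|g^{(\ell)}\|_2^2,\qquad\mu_\ell=\sum_ka_k\lambda_{k,\ell}.
\]
Clearly $a_0\leq\mu_0\leq1$.

Let $k\geq1$ and $k-\ell\in\{0,2,4,\ldots\}$. For $\ell\in\{0,1\}$, Stirling's formula gives $\lambda_{k,\ell}\asymp k^{-d/2}$. In general,
\[
\frac{\lambda_{k,\ell+2}}{\lambda_{k,\ell}}=\frac{k-\ell}{k+\ell+d+1}.
\]
This ratio is at most $e^{-\ell/k}$, and it is at least $e^{-2(2\ell+d+1)/k}$ if $\ell\leq k/2$. Hence $\lambda_{k,\ell}\lesssim k^{-d/2}e^{-\ell^2/(4k)}$, and $\lambda_{k,\ell}\gtrsim k^{-d/2}$ if $k\geq2\ell^2$. For $\ell\geq1$, Lemma \ref{lem.coef} now gives
\[
\psi(\ell^2)\ell^{-d}\lesssim\mu_\ell\lesssim\sum_{T\in\{1,2,4,\ldots\}}\psi(T)T^{-d/2}e^{-\ell^2/(8T)}\lesssim\psi(\ell^2)\ell^{-d}.
\]
The last step uses $\psi(T)\leq\psi(\ell^2)\max(T/\ell^2,\ell^2/T)^{1/2}$ and $d\geq2$. Thus
\begin{align}
\mu_\ell^{-1}\asymp L\ell^{d-1}+L^{-1}\ell^{d+1},\qquad\ell\geq1, \label{eq.mu}
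\end{align}
and the theorem follows.
\end{proof}

We will use the theorem in the following form. Say that a smooth function $g$ on $\R^{d+1}$ has {\it scale} $h\in(0,1]$ and {\it mass} $V$ if $\|\partial^\alpha g\|_2^2\lesssim Vh^{-2k}$ for all partial derivatives $\partial^\alpha$ of order $k\leq2d$. For an integer $k$, the seminorm $[g]_k$ is bounded by a constant times the largest $\|\partial^\alpha g\|_2$ of order at most $k$. Indeed, the spherical Laplacian has the eigenvalues $-\ell(\ell+d-1)$. By H\"older's inequality between $s=0$ and $s=2d$, and by Theorem \ref{thm.norm}, a function of scale $h$ and mass $V$ satisfies
\begin{align}
[g]_s^2\lesssim Vh^{-2s}\quad(0\leq s\leq2d),\qquad\|g\|_{\mH}^2\lesssim Vh^{-d}\Big(Lh+\frac1{Lh}\Big). \label{eq.scale}
\end{align}
From now on, $\chi:\R^{d+1}\to[0,1]$ is a fixed smooth function that is supported in the unit ball and equals one on the ball of radius $1/2$.

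\subsection{Proof of Theorem \ref{thm.oracle}}

Consider at least two distinct points $\bx_i\in\Sd$. Define
\[
G=\big(\kappa(\bx_i\cdot\bx_j)\big)_{i,j},\qquad r_i=\min_{j\neq i}|\bx_i-\bx_j|,\qquad D_i=1\wedge Lr_i .
\]

\begin{lem}
\label{lem.gram}
The matrix $G$ is invertible and $\by^\top G^{-1}\by\lesssim\sum_iy_i^2/D_i$ for all $\by$. Equivalently, $G-c\diag(D_i)$ is positive semidefinite for some $c=c(d)>0$.
\end{lem}

\begin{proof}
It suffices to construct $b\in\mH$ with $b(\bx_i)=y_i$ for all $i$ and $\|b\|_{\mH}^2\lesssim\sum_iy_i^2/D_i$. Indeed, $G$ is then invertible, and $\by^\top G^{-1}\by$ is the smallest squared norm of an interpolant.

For $j\geq0$, let $h_j=2^{-j-2}/L$ and $\mathcal I_j=\{i:2^{-j-1}<D_i\leq2^{-j}\}$. Put
\[
b_j=\sum_{i\in\mathcal I_j}y_i\,\chi\Big(\frac{\cdot-\bx_i}{h_j}\Big),\qquad b=\sum_jb_j,\qquad V_j=\sum_{i\in\mathcal I_j}y_i^2 .
\]
Since $h_j<r_i/2$ for $i\in\mathcal I_j$, all bumps have disjoint supports and $b$ interpolates. The function $b_j$ has scale $h_j$ and mass $V_jh_j^d$.

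Let $s=(d\pm1)/2$ and $j\leq k$. By \eqref{eq.scale}, the inner product of $b_j$ and $b_k$ belonging to $[\cdot]_s$ is bounded in absolute value by
\[
[b_j]_{s+1/2}[b_k]_{s-1/2}\lesssim2^{-(k-j)/2}\big(V_jh_j^{d-2s}\big)^{1/2}\big(V_kh_k^{d-2s}\big)^{1/2}.
\]
Summation gives $[b]_s^2\lesssim\sum_jV_jh_j^{d-2s}$. By Theorem \ref{thm.norm},
\[
\|b\|_{\mH}^2\lesssim\sum_jV_j\Big(1+Lh_j+\frac1{Lh_j}\Big)\lesssim\sum_iy_i^2/D_i .\qedhere
\]
\end{proof}

Let $A=G^{-1}$ and $B=\diag(1/A_{ii})A$. By the block inversion formula, $(B\by)_i$ is the leave-one-out residual at $\bx_i$. That is, it equals $y_i$ minus the value at $\bx_i$ of the minimum norm interpolant of the other observations.

\begin{lem}
\label{lem.loo}
The matrix $BG$ is diagonal with entries in $(0,1]$. For all $\by$,
\[
|B\by|^2\leq\sum_i\frac{(B\by)_i^2}{D_i}\lesssim\by^\top A\by\lesssim\sum_i\frac{y_i^2}{D_i}.
\]
If $y_i=g(\bx_i)$ with $g\in\mH$, then $\by^\top A\by\leq\|g\|_{\mH}^2$. In particular, $|B\one|\lesssim1$ for the vector $\one$ of ones.
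\end{lem}

\begin{proof}
The Schur complement $1/A_{ii}$ is the squared distance in $\mH$ from the kernel function at $\bx_i$ to the span of the other kernel functions. It is therefore at most $1\wedge\min_{j\neq i}(2-2\kappa(\bx_i\cdot\bx_j))$, and this is $O(D_i)$ by \eqref{eq.point}. With Lemma \ref{lem.gram},
\[
\sum_i(B\by)_i^2/D_i\lesssim\sum_iD_i(A\by)_i^2\lesssim\by^\top AGA\by=\by^\top A\by .
\]
The other claims follow from Lemma \ref{lem.gram}, the minimum norm property and $\|1\|_{\mH}\lesssim1$.
\end{proof}

We apply this to $\bX_0,\ldots,\bX_n$, where $\bX_0$ is an independent draw from $P$. The points are almost surely distinct. Condition \eqref{eq.reg} implies $P\{\delta(\bx,\cdot)\leq r\}\lesssim r^m$ for all $\bx\in\Sd$ and $r>0$. Let
\[
\zeta(\bx,\by)=\frac{\one(L|\bx-\by|\leq1)}{L|\bx-\by|}.
\]
Since $m>1$, summation over dyadic shells gives
\begin{align}
\sup_{\bx}\int\zeta(\bx,\cdot)\,dP\lesssim L^{-m},\qquad\text{while}\qquad\frac1{D_i}\leq1+\sum_{j\neq i}\zeta(\bX_i,\bX_j). \label{eq.zeta}
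\end{align}
Hence $E[1/D_i\,|\,\bX_i]\lesssim1$ if $L\geq n^{1/m}$.

For $n^{1/m}\leq L\leq n$, define the effective bandwidth $h$ by
\begin{align}
L=nh^{m-1}.\qquad\text{Then}\quad 1/L\leq h\leq1\quad\text{and}\quad\nu=Lh=nh^m\leq L. \label{eq.h}
\end{align}
The error decomposes as
\[
\widetilde f_n-f_0=(I_nf_0-f_0)-(I_n\fin-\fin)+I_n(\eps_1,\ldots,\eps_n).
\]

{\it Bias and initialization.} For a deterministic $f$, let $\mB(f)=E\|I_nf-f\|_P^2$. Its square root is a seminorm. By exchangeability, $\mB(f)=E|B\mathbf f|^2/(n+1)$, where $\mathbf f=(f(\bX_i))_{i=0}^n$. Lemma \ref{lem.loo} gives the two bounds
\begin{align}
\mB(f)\lesssim\|f\|_P^2,\qquad\mB(g)\lesssim\|g\|_{\mH}^2/n . \label{eq.bias}
\end{align}
Thus $\mB(f_0)$ is bounded by a constant times the infimum in the theorem. Now condition on $\fin$ and split it into $\fin-\fin(\bx_*)$ and the constant $\fin(\bx_*)$, for a fixed point $\bx_*$. By \eqref{eq.init} and \eqref{eq.bias},
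\[
E\|I_n\fin-\fin\|_P^2\lesssim L^{-2}+n^{-1}\lesssim v_n .
\]

{\it Variance.} Again by exchangeability,
\[
E\|I_n(\eps_1,\ldots,\eps_n)\|_P^2=\frac1{n+1}E\sum_{i\neq j}B_{ij}^2 .
\]
Split the power series of $\kappa$ at $T=h^{-2}$ to get
\[
G=a_0\one\one^\top+G_1+\gamma I+G_2 .
\]
Here $G_1$ is the kernel matrix of $\sum_{1\leq k\leq T}a_ku^k$. The kernel matrix of $\sum_{k>T}a_ku^k$ has diagonal part $\gamma I$ and off-diagonal part $G_2$. As $T\leq L^2$, Lemma \ref{lem.coef} gives
\[
\gamma\gtrsim\psi(2L^2)\gtrsim1,\qquad\frac{\tr G_1}{n+1}=\sum_{1\leq k\leq T}a_k\lesssim\frac{\sqrt T}L=\frac1\nu .
\]
Since $BG$ is diagonal, $M=\gamma B-BG$ has the same off-diagonal entries as $\gamma B$. Let $\Pi$ be the orthogonal projection onto the span of $\one$. Lemma \ref{lem.loo} shows that $\|M\Pi\|_F\lesssim1$. Moreover, $M(I-\Pi)=-B(G_1+G_2)(I-\Pi)$. Applying Lemma \ref{lem.loo} to the columns of $G_1$ and $G_2$, we get
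\[
\sum_{i\neq j}B_{ij}^2\lesssim1+\tr(G_1AG_1)+\sum_{i\neq j}\frac{(G_2)_{ij}^2}{D_i}.
\]
Both $G_1$ and $G-G_1$ are positive semidefinite. Hence $\|G_1^{1/2}AG_1^{1/2}\|\leq1$ and $\tr(G_1AG_1)\leq\tr G_1$.

For the last sum, \eqref{eq.zeta} and $|(G_2)_{01}|\leq1$ give
\[
E\big[(G_2)_{01}^2/D_0\big]\lesssim L^{-m}+(1+nL^{-m})E\big[(G_2)_{01}^2\big].
\]
Put $\delta=\delta(\bX_0,\bX_1)$ and $u=|\bX_0\cdot\bX_1|=1-\delta^2/2$. As $\arccos\sqrt u\geq\delta/\sqrt2$, the bound preceding \eqref{eq.point} yields
\[
|(G_2)_{01}|\leq u^{T/2}\big(\kappa(\sqrt u)-a_0\big)\lesssim\frac{e^{-\delta^2/(4h^2)}}{1+L\delta}.
\]
We sum over the shells $r<\delta\leq2r$ and obtain
\[
nE\big[(G_2)_{01}^2/D_0\big]\lesssim\frac n{L^m}+\frac n{L^2}\sum_{r\in\{1/L,2/L,4/L,\ldots\}}r^{m-2}e^{-r^2/(2h^2)} .
\]
The sum is $O(h^{m-2})$ for $m>2$, $O(\log(eLh))$ for $m=2$, and $O(L^{2-m})$ for $m<2$. By \eqref{eq.h}, the right-hand side is $O(v_n)$ in each case.

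Together with \eqref{eq.transfer}, we have shown that
\begin{align}
R(\widehat f_n,f_0)\lesssim\mB(f_0)+v_n . \label{eq.master}
\end{align}
The theorem follows from \eqref{eq.bias}. \qed

\subsection{Proofs of Theorems \ref{thm.cons} and \ref{thm.rate}}

\begin{proof}[Proof of Theorem \ref{thm.cons}]
The first claim is part of Theorem \ref{thm.lin}. Polynomials are dense in $L^2(P)$, and a fixed polynomial $g$ has $\|g\|_{\mH}^2=O(L)$ by Theorem \ref{thm.norm}. The two conditions are therefore sufficient by Theorem \ref{thm.oracle}.

If $L_n\lesssim n^{1/m}$ along a subsequence, then Theorem \ref{thm.lb}(i) gives inconsistency for every $f_0$. If $L_n\gtrsim n$ along a subsequence, then the lower bound in Theorem \ref{thm.lb}(ii) is a constant. Its proof below uses only finitely many regression functions in this case, and all of them are smooth. For one of them the risk does not tend to zero.
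\end{proof}

For large smoothness indices, we need a second bound on the bias.

\begin{lem}
\label{lem.source}
Let $m>2$ and $L\geq n^{1/m}$. Suppose that $g(\bx)=\int\kappa(\bx\cdot\by)w(\by)\,dP(\by)$ with $w\in L^2(P)$ and $\int w\,dP=0$. Then
\[
\mB(g)\lesssim\|w\|_P^2\Big(\frac1{n^2}+\frac1{nL^2}\Big).
\]
\end{lem}

\begin{proof}
Assume $\|w\|_P=1$, so that $|g|\leq1$. Put $\kappa_0=\kappa-a_0$. The vectors $\bg$ and $\bw$ of values at $\bX_0,\ldots,\bX_n$ satisfy
\[
\bg=\frac1n\Big(G\bw-a_0(\one^\top\bw)\one-(1-a_0)\bw\Big)+(\xi_i)_i,\qquad\xi_i=g(\bX_i)-\frac1n\sum_{j\neq i}\kappa_0(\bX_i\cdot\bX_j)w(\bX_j).
\]
We have $E|\bw|^2=E(\one^\top\bw)^2=n+1$. By Lemma \ref{lem.loo}, each of the three terms in the bracket contributes $O(n^{-2})$ to $\mB(g)$. The last term contributes at most a constant times $E[\xi_0^2/D_0]$.

Given $\bX_0$, the variable $\xi_0$ is the average of the centered i.i.d.\ variables $Z_j=g(\bX_0)-\kappa_0(\bX_0\cdot\bX_j)w(\bX_j)$. By \eqref{eq.point} and $m>2$, we have $\sup_{\by}\int\kappa_0(\bx\cdot\by)^2dP(\bx)\lesssim L^{-2}$, and so $EZ_1^2\lesssim L^{-2}$. By \eqref{eq.zeta}, $E[\zeta(\bX_0,\bX_1)Z_1^2]\lesssim L^{-m}$. Mixed terms vanish when $\xi_0^2$ is expanded, so
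\[
E[\xi_0^2/D_0]\leq E\xi_0^2+nE\big[\zeta(\bX_0,\bX_1)\xi_0^2\big]\lesssim\frac1{nL^2}+\frac1n\Big(\frac1{L^m}+\frac n{L^m}\cdot\frac1{L^2}\Big)\lesssim\frac1{nL^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
The lower bound follows from Theorem \ref{thm.lb}. If $L>c_0n$, part (ii) alone gives a constant.

For the upper bound we may assume $\beta=\beta^*$, after enlarging $K$. By \eqref{eq.h} and \eqref{eq.master}, it is enough to prove $\mB(f_0)\lesssim h^{2\beta}+1/\nu$.

Choose a smooth, compactly supported kernel on $\R^{d+1}$ with integral one and vanishing moments of orders $1,\ldots,\lceil\beta\rceil$. Let $g_j$ be the convolution of $f_0$ with this kernel at bandwidth $2^{-j}$. Put $u_0=g_0$ and $u_j=g_j-g_{j-1}$. Taylor's formula gives, for derivatives of any fixed order $k$,
\[
\|g_j-f_0\|_\infty\lesssim2^{-j\beta},\qquad\|\partial^\alpha u_j\|_\infty\lesssim2^{j(k-\beta)} .
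\]
Let $J$ be the largest integer with $2^J\leq1/h$. In particular, $2^J\leq L$.

Suppose first that $\beta<(m-1)/2$. Take smooth cutoffs $\omega_j$ that equal one on $\supp P$, vanish outside its $2^{-j}$-neighborhood, and have $k$-th derivatives of size $O(2^{jk})$. By \eqref{eq.reg}, this neighborhood is covered by $O(2^{jm})$ balls of radius $2^{1-j}$. Thus $\omega_ju_j$ has scale $2^{-j}$ and mass $2^{-j(2\beta+d-m)}$. By \eqref{eq.scale},
\[
\|\omega_ju_j\|_{\mH}^2\lesssim L2^{j(m-1-2\beta)},\qquad j\leq J .
\]
The function $g=\sum_{j\leq J}\omega_ju_j$ equals $g_J$ on $\supp P$, and $\|g\|_{\mH}^2\lesssim Lh^{2\beta-m+1}=nh^{2\beta}$. Hence $\mB(f_0)\lesssim h^{2\beta}$ by \eqref{eq.bias}.

It remains to treat a full design with $(d-1)/2\leq\beta\leq d-1$. Let $g=g_J$. Since $u_j$ has scale $2^{-j}$ and mass $2^{-2j\beta}$, summation gives $[g]_s\lesssim h^{\beta-s}$ for each fixed $s\in(\beta,2d]$. The bound also holds for $s=\beta=d-1$, because then the derivatives of $g$ up to order $d-1$ are bounded.

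Let $w$ be $\sum_{\ell\geq1}g^{(\ell)}/\mu_\ell$ divided by the density of $P$. Then $g-\overline g$ and $w$ are related as in Lemma \ref{lem.source}. By \eqref{eq.mu} and $Lh\geq1$,
\[
\|w\|_P\lesssim L[g]_{d-1}+L^{-1}[g]_{d+1}\lesssim Lh^{\beta-d+1}=nh^\beta .
\]
Using \eqref{eq.bias} for $f_0-g$ and for the constant $\overline g$, we obtain $\mB(f_0)\lesssim h^{2\beta}+n^{-1}+nh^{2\beta}/L^2$. Since $2\beta\geq d-2$, the last term is at most $nh^{d-2}/L^2=1/\nu$.
\end{proof}

\subsection{Proofs for Section \ref{sec.lb}}

In this subsection $h\in(0,1]$ is a free parameter. Choose a maximal set $\bz_1,\ldots,\bz_N\in\supp P$ with mutual distances larger than $2h$, and put $\chi_r=\chi((\cdot-\bz_r)/h)$. The supports of these functions are disjoint. By \eqref{eq.reg}, $N\asymp h^{-m}$ and $\int\chi_r\,dP\asymp\|\chi_r\|_P^2\asymp h^m$.

\begin{proof}[Proof of Theorem \ref{thm.lb}(i)]
We show that $I_n$ nearly reproduces $N$ orthonormal functions, and that this forces a variance of order at least $N/n$. For constants $M_0,M_1\geq1$ to be chosen, take
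\[
h=M_1\max\big\{n^{-1/m},(L/n)^{1/(m-1)}\big\}.
\]
We have $h\leq1$ if $c_0=M_1^{1-m}$ and $n$ is large. The functions $e_r=\chi_r/\|\chi_r\|_P$ are orthonormal in $L^2(P)$, and $\sum_re_r^2\lesssim h^{-m}$ pointwise.

Let $I_n^*f$ be equal to $I_nf$ at the points within distance $M_0n^{-1/m}$ of the sample, and zero elsewhere. A given point of $\supp P$ is farther than this from the sample with probability at most $\exp(-M_0^m/C_P)$. If $r_i\leq M_0n^{-1/m}$, then $D_i\leq M_0(1\wedge Ln^{-1/m})$. Exchangeability, the weighted inequality in Lemma \ref{lem.loo} and \eqref{eq.scale} therefore give
\begin{align*}
E\|I_n^*e_r-e_r\|_P^2&\lesssim e^{-M_0^m/C_P}+\frac{M_0(1\wedge Ln^{-1/m})}{nh^m}\Big(Lh+\frac1{Lh}\Big)\lesssim e^{-M_0^m/C_P}+M_0M_1^{1-m}.
\end{align*}
The last step is checked separately for $L\leq n^{1/m}$ and for $L\geq n^{1/m}$.

Choose first $M_0$ and then $M_1$ so large that the left-hand side is at most $1/8$. By Markov's inequality, with probability at least $1/2$ we have $\sum_r\|I_n^*e_r-e_r\|_P^2\leq N/4$, and hence $\sum_r\langle I_n^*e_r,e_r\rangle_P\geq N/2$.

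Write $I_n\by=\sum_iy_iw_i$ and $I_n^*\by=\sum_iy_iw_i^*$, so that $|w_i^*|\leq|w_i|$. Let $V=\sum_i\|w_i\|_P^2$. On the above event, the Cauchy--Schwarz and Bessel inequalities give
\[
\frac{N^2}4\leq\Big(\sum_{i,r}e_r(\bX_i)\langle w_i^*,e_r\rangle_P\Big)^2\leq V\sum_{i,r}e_r(\bX_i)^2\lesssim Vnh^{-m}.
\]
Thus $V\gtrsim1/(nh^m)\asymp1\wedge(n/L^m)^{1/(m-1)}$.

Given the design and the initialization, $Z=\widetilde f_n-f_0$ is a Gaussian element of $L^2(P)$. The eigenvalues $s_k$ of its covariance sum to $V$. Whatever its mean is, we have conditionally, for $t>0$,
\[
\Pr\big(\|Z\|_P^2\leq tV\big)\leq\sqrt e\,Ee^{-\|Z\|_P^2/(2tV)}\leq\sqrt e\prod_k\Big(1+\frac{s_k}{tV}\Big)^{-1/2}\leq\sqrt{et}.
\]
Taking $t=1/12$ proves the lower bound for $\widetilde f_n$. The bound is at least of order $1/n$, so \eqref{eq.transfer} transfers it to $\widehat f_n$.
\end{proof}

For the other two parts, generate $\widetilde f_n$ under $f_0=f$ and under $f_0=0$ with the same design, errors and initialization. The two estimates differ by $I_nf$. The triangle inequality gives
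\begin{align}
R(\widetilde f_n,f)+R(\widetilde f_n,0)\geq\tfrac12E\big[1\wedge\|I_nf-f\|_P^2\big]. \label{eq.two}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm.lb}(ii)]
Let $h$ be the largest power of two below $c_1(1\wedge L/n)^{1/(m-1)}$, where $c_1$ is a small constant. For $r\leq N/2$, choose $t_r\asymp1$ such that $\widetilde\chi_r=\chi_{2r-1}-t_r\chi_{2r}$ has $P$-mean zero. For a small constant $c_2$, all functions
\[
f=c_2h^\beta\sum_{r\leq N/2}\pm\widetilde\chi_r
\]
belong to $\mC^\beta(K)$. They have the same norm, and $\|f\|_P\asymp h^\beta$.

Let $Q(f)=\iint\kappa(\bx\cdot\by)f(\bx)f(\by)\,dP(\bx)\,dP(\by)$. The support $U_r$ of $\widetilde\chi_r$ has measure $O(h^m)$. Splitting the integral at $\delta=h$ gives $\int_{U_r}\delta(\bx,\cdot)^{-1}dP\lesssim h^{m-1}$ for all $\bx$. The constant $a_0$ does not contribute to $Q(\widetilde\chi_r)$, so \eqref{eq.point} yields $Q(\widetilde\chi_r)\lesssim h^{2m-1}/L$. By averaging over the signs, we find one $f$ with $Q(f)\lesssim\|f\|_P^2h^{m-1}/L$.

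The reproducing property gives $\langle I_nf,f\rangle_P^2\leq\|I_nf\|_{\mH}^2Q(f)$. By Lemma \ref{lem.gram} and \eqref{eq.zeta}, $E\|I_nf\|_{\mH}^2\lesssim n\|f\|_P^2$. Hence
\[
E\langle I_nf,f\rangle_P^2\lesssim c_1^{m-1}\|f\|_P^4 .
\]
For small $c_1$, we have $\langle I_nf,f\rangle_P\leq\|f\|_P^2/2$ with probability at least $1/2$. On this event $\|I_nf-f\|_P\geq\|f\|_P/2$. If $h^{2\beta}\geq1/n$, the claim follows from \eqref{eq.two} and \eqref{eq.transfer}. Otherwise $L\leq c_0n$ for large $n$, and the claim follows from part (i).

If $L\gtrsim n$, then $h$ takes only finitely many values, so only finitely many functions $f$ occur. This is the fact used in the proof of Theorem \ref{thm.cons}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lb}(iii)]
By part (i), we may assume that $n/L^d$ is smaller than any given constant. Let $f(\bx)=c_3x_1$, with $c_3>0$ so small that $f\in\mC^\beta(K)$. This is a harmonic of degree one. Therefore $\langle f,g\rangle_2=\mu_1\langle f,g\rangle_{\mH}$ for all $g\in\mH$, and $\mu_1\asymp1/L$.

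Let $b$ be the interpolant of $(f(\bX_i))_{i=1}^n$ constructed in Lemma \ref{lem.gram}. Then $|\langle f,b\rangle_2|\lesssim n/L^d$, and so $\langle f,f-b\rangle_{\mH}\gtrsim L$. Also $E\|f-b\|_{\mH}^2\lesssim L+n\lesssim n$.

The function $e=f-I_nf$ is the orthogonal projection of $f$ in $\mH$ onto the functions that vanish at the sample, and $f-b$ is such a function. With probability at least $1/2$, we thus have
\[
\|e\|_P\gtrsim\langle f,e\rangle_2=\mu_1\|e\|_{\mH}^2\geq\mu_1\frac{\langle f,f-b\rangle_{\mH}^2}{\|f-b\|_{\mH}^2}\gtrsim\frac Ln .
\]
Now use \eqref{eq.two} and \eqref{eq.transfer}.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm.lin}}

We use four standard facts, see \cite{Ver}. In them, $0<t\leq1$ and $c>0$ is a constant.
\begin{itemize}
\item[(F1)] An average of $p$ i.i.d.\ variables with sub-exponential norm $O(1)$ is within $t$ of its mean with probability at least $1-2e^{-cpt^2}$.
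\item[(F2)] If $\bw\sim\mathcal N(0,2I_p/p)$ and $M$ is a fixed matrix, then $|\bw^\top M\bw-2\tr(M)/p|\leq t\|M\|$ with probability at least $1-2e^{-cpt^2}$.
\item[(F3)] The unit sphere of $\R^s$ has a $1/4$-net of size at most $9^s$. Maximizing $|M\bu|$ or $|\bu'^\top M\bu|$ over such nets gives at least $\|M\|/2$.
\item[(F4)] A matrix with at most $p$ rows and columns and i.i.d.\ $\mathcal N(0,2/p)$ entries has norm at most $4$ with probability at least $1-2e^{-cp}$.
\end{itemize}

Put $q=p/(d+1)$. For an input $\bx$, define the rescaled layers
\[
\bz_1=(W_0\bx-\bv_1)/\sqrt q,\qquad\by_l=\sigma(\bz_l),\qquad\bz_{l+1}=W_l\by_l-\bv_{l+1}/\sqrt q,
\]
so that $f_\vartheta(\bx)=\sqrt q\,W_L\by_L$. Let $S_l$ be the diagonal $0$-$1$ matrix that indicates the positive entries of $\bz_l$. For $1\leq l<k\leq L+1$, set
\[
J_{k,l}=W_{k-1}S_{k-1}\cdots S_{l+1}W_l,\qquad\bb_l=S_lJ_{L+1,l}^\top,\qquad\bb_{L+1}=1 .
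\]
The normalized gradient $\bg_\vartheta(\bx)=\nabla_\vartheta f_\vartheta(\bx)/\sqrt{qL}$ has the blocks
\begin{align}
\frac{\bb_{l+1}\by_l^\top}{\sqrt L}\ \text{ for }W_l,\qquad-\frac{\bb_l}{\sqrt{qL}}\ \text{ for }\bv_l\quad(1\leq l\leq L),\qquad\frac{\bb_1\bx^\top}{\sqrt{qL}}\ \text{ for }W_0 . \label{eq.grad}
\end{align}
Let $\Theta$ be the Euclidean ball of radius $\omega=p^{-1/4}$ around $\vartheta_{\rm in}$.

\begin{lem}
\label{lem.width}
Let $p$ be sufficiently large and $L\leq p^{1/100}$. Fix $\bx,\bx'\in\Sd$. With probability at least $1-\exp(-p^{1/3})$, the initial network satisfies $|\by_L(\bx)\cdot\by_L(\bx')-\rho_L(\bx\cdot\bx')|\leq p^{-1/5}$, and
\begin{align}
\sup_{\vartheta,\vartheta'\in\Theta}\big|\bg_\vartheta(\bx)\cdot\bg_{\vartheta'}(\bx')-\kappa(\bx\cdot\bx')\big|\leq p^{-1/50}. \label{eq.ntk}
\end{align}
\end{lem}

\begin{proof}
Unless marked by a tilde, all quantities refer to $\vartheta_{\rm in}$. A prime on a layer quantity refers to the input $\bx'$, and $\rho_l=\rho_l(\bx\cdot\bx')$. The estimates are applied to both inputs, and also to the pairs $(\bx,\bx)$ and $(\bx',\bx')$. Let $s=\lceil p^{0.9}\rceil$ and $\xi=p^{-0.045}$. The exceptional events below have total probability $O(p^2e^{-c\sqrt p})$.

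{\it (I) Forward pass.} Put $\by_0=\bx$. Given the earlier layers, the coordinates of $(\bz_l,\bz_l')$ are i.i.d.\ centered Gaussian pairs. Their covariance is $2/p$ times the Gram matrix of $\by_{l-1},\by_{l-1}'$. For standard normal $Z,Z'$ with correlation $u$, we have $2E[\sigma(Z)\sigma(Z')]=\varphi(u)$ and $2\Pr(Z>0,Z'>0)=\varphi'(u)$, see \cite{CS}. The function $\varphi$ is $1$-Lipschitz and $\varphi'$ is $1/2$-H\"older. Applying (F1) with $t=p^{-1/4}$ in each layer, we get
\begin{align}
\by_l\cdot\by_l'=\rho_l+O(Lp^{-1/4}),\qquad\frac2p\tr(S_lS_l')=\varphi'(\rho_{l-1})+O(L^{1/2}p^{-1/8}). \label{eq.forward}
\end{align}
In particular, $1/2\leq|\by_l|\leq2$. Each coordinate of $\bz_l$ then has modulus at most $p^{-0.62}$ with conditional probability $O(p^{-0.12})$. By (F1), there are at most $s/2$ such coordinates.

{\it (II) Jacobians.} Fix $l$ and a unit vector $\bu_l\in\R^p$, and let $\bu_{k+1}=S_{k+1}W_k\bu_k$. Then $J_{k+1,l}\bu_l=W_k\bu_k$. If $\bw_r$ denotes the rows of $W_k$, we have
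\[
|\bu_{k+1}|^2=\sum_r\one(\bw_r\cdot\by_k>0)(\bw_r\cdot\bu_k)^2 .
\]
Given the earlier layers, the mean of this sum is at most $|\bu_k|^2$, by the symmetry $\bw_r\mapsto-\bw_r$. By (F1) with $t=1/L$, we have $\max_{k\leq L}|\bu_k|\leq2$ with probability at least $1-2Le^{-cp/L^2}$.

Split the coordinates into $O(L^2)$ blocks of size at most $c'p/L^2$, for a small constant $c'$. A union bound over nets, together with (F3) and (F4), shows that $J_{k,l}$ has norm $O(1)$ on each block.

Next, take nets for all coordinate subspaces of dimension $s$. They have at most $(9p)^s$ points in total. Since $s\log p=o(p/L^2)$, the bound $|\bu_k|\leq2$ holds simultaneously for all these starting vectors. For a fixed unit vector $\bu'$, the variable $\bu'^\top W_k\bu_k$ is conditionally $\mathcal N(0,2|\bu_k|^2/p)$. It is therefore $O(\sqrt{s\log(p)/p})=o(\xi)$ simultaneously for all pairs of net points. We conclude that
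\begin{align}
\|J_{k,l}\|\lesssim L,\qquad\|Q'J_{k,l}Q\|\leq\xi \label{eq.jac}
\end{align}
for all $l<k$ and all coordinate projections $Q,Q'$ of rank at most $s$. For $k=L+1$, this includes $Q'=1$.

{\it (III) The kernel at initialization.} Fix $l$. Let $U_l=S_l$, $U_{k+1}=S_{k+1}W_kU_k$, $M_k=U_kU_k'^\top$ and $t_k=2\tr(M_k)/p$. The matrix $M_k$ is independent of $W_k$, and $\|M_k\|\lesssim L^2$ by \eqref{eq.jac}. By (F2), every row of $W_k$ satisfies $\bw_r^\top M_k\bw_r=t_k+O(L^2p^{-1/4})$. Hence
\begin{align*}
t_{k+1}&=\frac2p\sum_r(S_{k+1}S_{k+1}')_{rr}\,\bw_r^\top M_k\bw_r=\frac2p\tr(S_{k+1}S_{k+1}')\big(t_k+O(L^2p^{-1/4})\big),\\
\bb_l\cdot\bb_l'&=W_LM_LW_L^\top=t_L+O(L^2p^{-1/4}).
\end{align*}
Iterating and using \eqref{eq.forward}, we get $\bb_l\cdot\bb_l'=\prod_{j=l-1}^{L-1}\varphi'(\rho_j)+O(p^{-0.1})$. In particular, $|\bb_l|\lesssim1$. By \eqref{eq.grad} and \eqref{eq.kappa},
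\[
\bg_{\vartheta_{\rm in}}(\bx)\cdot\bg_{\vartheta_{\rm in}}(\bx')=\kappa(\bx\cdot\bx')+O(p^{-0.1}).
\]

{\it (IV) Perturbation.} This step is deterministic. Replace each $S_j$ in $J_{k,l}$ by a diagonal matrix $S_j+E_j$ with entries in $[0,1]$, where $E_j$ has at most $s$ non-zero entries. Expanding the product gives at most $L^r$ terms of the form
\[
J_{k,j_r}E_{j_r}J_{j_r,j_{r-1}}\cdots E_{j_1}J_{j_1,l}
\]
for each $r\geq1$. By \eqref{eq.jac}, such a term has norm $O(L^2\xi^{r-1})$, and norm $O(L\xi^r)$ if $k=L+1$. The modified products therefore have norm at most $CL^3$ for a constant $C$, and $J_{L+1,l}$ changes by $O(L^2\xi)$.

Suppose that, in addition, each $W_j$ is changed by at most $\omega$ in norm. A second expansion shows that the products change by at most
\[
\sum_{r\geq1}(L\omega)^r(CL^3)^{r+1}\lesssim L^7\omega\leq\xi .
\]
Both conclusions thus remain true.

Now let $\widetilde\vartheta\in\Theta$. We show by induction on $k$ that $|\widetilde\bz_k-\bz_k|\lesssim L^4\omega$, and that $\widetilde S_k$ and $S_k$ differ in at most $s$ entries. We can write $\widetilde\by_j-\by_j=\overline S_j(\widetilde\bz_j-\bz_j)$, where $\overline S_j$ is diagonal with entries in $[0,1]$ and agrees with $S_j$ wherever $\widetilde S_j$ does. Then
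\[
\widetilde\bz_1-\bz_1=O(\omega),\qquad\widetilde\bz_{j+1}-\bz_{j+1}=\widetilde W_j\overline S_j(\widetilde\bz_j-\bz_j)+O(\omega)
\]
in Euclidean norm. Unroll this recursion up to layer $k$. By the induction hypothesis on the $\widetilde S_j$ with $j<k$, all products that occur have norm $O(L^3)$. This gives $|\widetilde\bz_k-\bz_k|\lesssim L^4\omega$, with a constant that does not depend on $k$. By (I), the number of entries in which $\widetilde S_k$ and $S_k$ differ is at most
\[
s/2+O(L^8\omega^2p^{1.24})\leq s/2+O(p^{0.82})\leq s .
\]
This completes the induction.

It follows that
\[
|\widetilde\bb_l-\bb_l|\leq\|\widetilde J_{L+1,l}-J_{L+1,l}\|+\|J_{L+1,l}(\widetilde S_l-S_l)\|\lesssim L^2\xi .
\]
By \eqref{eq.grad}, $|\bg_{\widetilde\vartheta}(\bx)-\bg_{\vartheta_{\rm in}}(\bx)|\lesssim L^2\xi+L^4\omega\lesssim p^{-0.025}$. Together with (III), this proves \eqref{eq.ntk}.
\end{proof}

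\begin{proof}[Proof of Theorem \ref{thm.lin}]
Conditioning on successive layers gives $E|\by_L|^2=1$ and $E|\by_L|^4=(1+5/p)^L\lesssim1$. Integrating over $W_L$, we find
\[
E\big[\fin(\bx)^2\big]=\frac2{d+1},\qquad E\big[(\fin(\bx)-\fin(\bx'))^2\big]=\frac2{d+1}E|\by_L-\by_L'|^2 .
\]
Apply Lemma \ref{lem.width}, and use the Cauchy--Schwarz inequality on its exceptional event. The last expectation is then at most $2(1-\rho_L)+O(p^{-1/5})$. Lemma \ref{lem.kernel} gives \eqref{eq.init}.

Call $\bx$ {\it good} if \eqref{eq.ntk} holds for all pairs $(\bx,\bX_i)$, $i=1,\ldots,n$. Let $G$ be the kernel matrix of $\bX_1,\ldots,\bX_n$ and let $\be_0=(\fin(\bX_i)-Y_i)_i$. With probability $1-O(n^{-2})$, all of the following hold.
\begin{itemize}
\item All $\bX_i$ are good, and the points that are not good have $P$-measure at most $\exp(-p^{1/4})$. This follows from Lemma \ref{lem.width}, Fubini's theorem and Markov's inequality.
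\item We have $\|W_0\|\leq4\sqrt q$ and $\|W_l\|\leq4$ for $l\geq1$, by (F4).
\item We have $|\be_0|\leq n^2$, since $E|\be_0|^2\lesssim n$.
\item The design points are $n^{-4}$-separated, by \eqref{eq.reg}. Lemma \ref{lem.gram} then shows that the eigenvalues of $G$ lie in $[n^{-5},n]$.
\end{itemize}
We work on this event. By \eqref{eq.width}, $\tau:=\eta qL\leq n^{-8}$ and $p^{-1/50}\leq n^{-20}$.

Along a line segment in parameter space, $f_\vartheta(\bx)$ is continuous and piecewise polynomial. Its derivative is given by backpropagation except at finitely many points. Indeed, on each piece a pre-activation either has finitely many zeros or vanishes identically, and in the second case its derivative vanishes too. Consider an update with batch $I$ that starts and ends in $\Theta$. By \eqref{eq.ntk}, it changes the network at a good point $\bx$ by
\begin{align}
-\tau\sum_{i\in I}\widetilde e_i\big(\kappa(\bx\cdot\bX_i)+\Delta_i(\bx)\big),\qquad|\Delta_i(\bx)|\leq n^{-20}. \label{eq.step}
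\end{align}
Here $\widetilde e_i$ is the residual $f_\vartheta(\bX_i)-Y_i$ at the time when observation $i$ is used.

Consider an epoch that stays in $\Theta$, with residual vectors $\be$ at its start and $\be_+$ at its end. By \eqref{eq.step}, no residual moves by more than $2\tau\sqrt n|\widetilde\be|$ during the epoch. Hence $|\widetilde\be|\leq2|\be|$ and $|\widetilde\be-\be|\leq4\tau n|\be|$. The same bounds hold in an incomplete epoch, for the indices used up to and including the current batch. Summing \eqref{eq.step} over the epoch gives
\[
|\be_+-(I-\tau G)\be|\leq\tau(4\tau n^2+2n^{-19})|\be|\leq\tfrac12\tau n^{-5}|\be| .
\]
Thus $|\be_+|\leq(1-\tau n^{-5}/2)|\be|$, and the sum of $\tau|\widetilde\be|$ over the epochs is at most $4n^7$.

An update that starts in $\Theta$ has length at most $2\tau(qL)^{-1/2}\sum_{i\in I}|\widetilde e_i|$. The total length of the path, up to and including a first update that leaves $\Theta$, would therefore be $O(n^8/\sqrt p)=o(\omega)$. So the path never leaves $\Theta$, and it has finite length. The parameters converge and the residuals tend to zero.

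Let $\mathbf a$ be the sum of $-\tau\widetilde\be$ over all epochs, and let $\mathbf k(\bx)=(\kappa(\bx\cdot\bX_i))_i$. By \eqref{eq.step},
\[
\widehat f_n(\bx)=\fin(\bx)+\mathbf k(\bx)^\top\mathbf a+O(n^{-12})
\]
at all good points. Evaluating this at the design points gives $|G\mathbf a+\be_0|\lesssim n^{-11.5}$. Since $\widetilde f_n(\bx)=\fin(\bx)-\mathbf k(\bx)^\top G^{-1}\be_0$ and $|\mathbf k(\bx)|\leq\sqrt n$, we obtain $|\widehat f_n-\widetilde f_n|\lesssim n^{-6}$ at all good points.

At every point, the bounds on the weight matrices give $|\widehat f_n-\widetilde f_n|\leq2\sqrt q\,6^{L+1}+n^8$. The square of this bound, multiplied by $\exp(-p^{1/4})$, is $o(n^{-2})$. Hence $\|\widehat f_n-\widetilde f_n\|_P\leq1/n$.
\end{proof}

\end{document}
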